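\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bn}{\bar\nabla}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\arccot}{\operatorname{arccot}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{$C^{1,1}$ geodesics in the space of positive Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53D12; Secondary: 58E10, 35J60, 35J70}

\begin{abstract}
We prove that any two $C^1$-small exact deformations of a closed positive Lagrangian in an almost Calabi-Yau manifold are joined by a $C^{1,1}$ geodesic of positive Lagrangians. Nothing is assumed about the topology, the phase, or the intersection of the endpoints. As an application, Solomon's metric is locally nonpositively curved in the sense of Alexandrov. We also obtain $C^k$ geodesics between nearby points, both in this space and in the space of volume forms.
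\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed Riemannian manifold. Donaldson \cite{Don} described the volume forms of fixed total volume by the space
\[
\mathcal H=\{\vp\in C^\infty(M)~|~1+\Delta\vp>0\},
\]
and gave it the metric $\int_M\dot\vp^2(1+\Delta\vp)dV$. Its geodesics satisfy
\begin{equation}\label{Don}
\Phi_{tt}(1+\Delta\Phi)-|\nabla\Phi_t|^2=0.
\end{equation}
Chen-He \cite{CH} constructed weak solutions and deduced that $\mathcal H$ is a nonpositively curved metric space. Chu \cite{Chu} showed that these solutions are $C^{1,1}$. The corresponding results for K\"ahler potentials are in \cite{Chen,CC,CTW}. All of them depend on the concavity of the equation.

Equation \eqref{Don} is the model case of a geodesic equation in Calabi-Yau geometry which is not concave in general. Let $(X,\omega,J,\Omega)$ be an almost Calabi-Yau manifold of complex dimension $n\geq2$, that is, a K\"ahler manifold with a nowhere vanishing holomorphic $n$-form. Let $L\subset X$ be a closed connected oriented Lagrangian, with induced metric $g$ and Levi-Civita connection $\nabla$. We assume that $L$ is \emph{positive}: $\re\Omega|_L>0$. The argument $\theta_L\in(-\frac\pi2,\frac\pi2)$ of $\Omega|_L$ is called the phase.

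By a \emph{chart} we mean a Weinstein identification of a tubular neighborhood of $L$ with a neighborhood of the zero section of $T^*L$, with $\omega=dx\wedge dp$. For a function $u$ on $L$, let $L_u$ be the graph of $du$. Let $\theta_u$ be its phase, with the branch determined by continuity from $u=0$. We call $u$ positive if $|\theta_u|<\frac\pi2$. On such functions Solomon \cite{S1} introduced the metric
\[
\|h\|_u^2=\int_{L_u}h^2\re\Omega .
\]
(He normalizes the additive constant in $u$; we keep it, as for $\mathcal H$.) For a path $u(x,t)$, write $h=u_t$ and $\iota(x,t)=(x,d_xu)$. The geodesic equation is
\begin{equation}\label{geo}
dh\wedge\iota^*\re\Omega=0\quad\text{on }L\times[0,1],\qquad u(\cdot,0)=u_0,\quad u(\cdot,1)=u_1.
\end{equation}
For $u\in C^{1,1}$ it is understood almost everywhere. For $\delta>0$, a \emph{$\delta$-geodesic} is a smooth path of positive functions satisfying
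\begin{equation}\label{dgeo}
dh\wedge\iota^*\re\Omega+\delta\,dt\wedge\iota^*\im\Omega=0.
\end{equation}

If $X$ is Calabi-Yau and $\theta_L$ is the constant $\tau-\frac\pi2$, then $\re\Omega$ restricts to $\tau(1+\Delta\vp)dV+O(\tau^2)$ on $L_{\tau\vp}$. So \eqref{Don} is formally a limit of \eqref{geo}. On a flat $2$-torus it is a special case, since $\re(-i\,dz_1\wedge dz_2)$ restricts to $(1+\Delta\vp)dx$ on the graph of $\frac x2+\nabla\vp$. In this example $C^2$ geodesics do not exist in general \cite{DL}, and smooth nondegenerate ones can fail to exist between arbitrarily close endpoints \cite{Hu1}.

Solomon \cite{S1,S2} showed that his metric has nonpositive sectional curvature, and that special Lagrangians are the critical points of a functional which is convex along geodesics. The existence of geodesics is the basic analytic problem of this program. For graphs in $\mathbf C^n$, Rubinstein-Solomon \cite{RS} found continuous viscosity solutions (see also \cite{Del}). Solomon-Yuval constructed geodesics between symmetric spheres in Milnor fibers \cite{SY1}. They also proved that a geodesic between spheres meeting transversally at two points survives perturbation of the endpoints \cite{SY2}. The mirror equation has $C^{1,1}$ solutions when the phase is hypercritical, which is the concave case \cite{CY,CCL}. To our knowledge, no existence theorem was available near a general positive Lagrangian. Our main result provides one.

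\begin{theorem}\label{T1}
Fix a chart whose fibers are orthogonal to $L$. Let $\alpha_\pm$ be positive continuous functions on $L$ with $n\alpha_\pm<\frac\pi2\mp\theta_L$. There is $\ve_0>0$ such that any $u_0,u_1\in C^\infty(L)$ satisfying
\begin{equation}\label{hyp}
|u_i|\leq\ve_0,\qquad -(\tan\alpha_-)g\leq\nabla^2u_i\leq(\tan\alpha_+)g
\end{equation}
are joined by a geodesic $u\in C^{1,1}(L\times[0,1])$ with $\operatorname{ess\,sup}|\theta_u|<\frac\pi2$. It is the only geodesic in this chart with these properties.
\end{theorem}

In particular, the geodesic does not degenerate: it consists of uniformly positive Lipschitz Lagrangians. In the flat example above, the range of Hessians allowed in \eqref{hyp} corresponds to strict convexity of $\frac{|x|^2}4+\vp$. This is the condition under which Hu \cite{Hu2} proved nondegeneracy of K\"ahler geodesics on flat tori.

The main observation is that concavity depends on the chart, while \eqref{dgeo} does not. We call a chart \emph{tilted} if along $L$ its fibers are tangent to $(\cos\alpha+\sin\alpha\,J)TL$, where $\alpha$ is a smooth function with $0<n\alpha<\frac\pi2-\theta_L$. Such charts always exist, because any Lagrangian complement of $TL$ is tangent to the fibers of some chart. In a tilted chart \eqref{dgeo} is concave, and we prove the following estimate, which allows arbitrarily large Hessians.

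\begin{theorem}\label{T2}
Fix a tilted chart and $\Lambda>0$. There is $\ve_0>0$ with the following property. If $u_0,u_1$ are smooth and positive, $|u_i|\leq\ve_0$ and $\nabla^2u_i\leq\Lambda g$, then for all small $\delta$ they are joined by a $\delta$-geodesic $u^\delta$, and
\[
\|u^\delta\|_{C^2(L\times[0,1])}\leq C
\]
with $C$ independent of $\delta$. Consequently \eqref{geo} has a $C^{1,1}$ solution with $\re\Omega\geq0$ on each slice.
\end{theorem}

Theorem \ref{T1} follows by applying the estimate in two charts, tilted in opposite directions. For endpoints which are close in a stronger norm, the geodesic is classical.

\begin{theorem}\label{T3}
For each $k\geq2$ there are $m_k$ and $\ve_k>0$ such that the geodesic in Theorem \ref{T1} is $C^k$ whenever $\|u_i\|_{C^{m_k}}\leq\ve_k$. Likewise, each $\vp_*\in\mathcal H$ has a $C^{m_k}$-neighborhood in which any two points are joined by a $C^k$ solution of \eqref{Don} with $1+\Delta\Phi>0$.
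\end{theorem}

For K\"ahler potentials, and hence for $\mathcal H$ when $\dim M=2$, such a result is due to Chen-Feldman-Hu \cite{CFH}. By \cite{Hu1}, one cannot take $k=\infty$.

\begin{corollary}\label{C4}
The functions satisfying \eqref{hyp} lie in a connected open set $\cU\subset C^\infty(L)$ of positive functions, any two of which are joined by a geodesic as in Theorem \ref{T1}. The infimum $d$ of the lengths of paths in $\cU$ is a metric, it equals the length of this geodesic, and the completion of $(\cU,d)$ is a $\mathrm{CAT}(0)$ space.
\end{corollary}

These results are local. We do not construct geodesics between distant Lagrangians, and we do not compare with paths that leave $\cU$.

Tilting the chart is a version of the Lewy-Yuan rotation (see \cite{Yuan}). The approximation \eqref{dgeo} goes back to \cite{RS,CY}. Section \ref{S3} uses the classical energy method for degenerate elliptic equations \cite{OR}, and Section \ref{S6} follows the argument of \cite{Chen,CC}.

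\section{Preliminaries}\label{S2}
We first write the equations in an arbitrary chart. Let $Dp_j$ be the connection forms of $\nabla$ on $T^*L$, in an orthonormal frame. Since $J$ is compatible with $\omega$, the $(1,0)$-forms have a basis $Dp_j+(A-iG)_{jk}dx^k$, where $A(x,p)$ and $G(x,p)$ are real symmetric and $G>0$. Therefore
\[
\Omega|_{L_u}=c\,\det(\nabla^2u+A-iG)\,dV
\]
for a nowhere vanishing function $c(x,p)$. Here and below, coefficients are evaluated at $(x,\nabla u)$. For a real symmetric matrix $S$ of any size, put
\[
Q(S)=\sum_j\arccot\lambda_j(S),\qquad \arccot\in(0,\pi).
\]
With $E=G^{-1/2}$, and $\beta=\frac\pi2+\arg c$ for the appropriate branch, we get
\begin{equation}\label{phase}
\theta_u=\beta-\tfrac\pi2-Q(S_u),\qquad S_u=E(\nabla^2u+A)E.
\end{equation}
If the fibers are tangent to $(\cos\alpha+\sin\alpha\,J)TL$, then $A-iG=\sin\alpha\,e^{-i\alpha}g$ at $p=0$. Hence
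\begin{equation}\label{beta}
\beta=\tfrac\pi2+\theta_L+n\alpha\quad\text{on }L.
\end{equation}

Let $s=\sqrt\delta\,t$. Write $\bar g$ and $\bn$ for the product metric and connection on $L\times[0,\sqrt\delta]$. In the $s$-direction, extend $A$ by $0$ and $E$ by $1$. Define
\[
W=E(\bn^2u+A)E,\qquad z=u_{tt}-i\delta-\nabla u_t^{T}(\nabla^2u+A-iG)^{-1}\nabla u_t .
\]
Then $\im z<0$, and we take $\arg z\in(-\pi,0)$. The Schur complement formula gives $Q(W)=Q(S_u)-\arg z$ modulo $2\pi$. Equality holds when $\nabla u_t=0$, hence always, so
\[
\beta-Q(W)=\tfrac\pi2+\theta_u+\arg z.
\]
The left side of \eqref{dgeo} is the imaginary part of $(\delta\,dt+i\,dh)\wedge\iota^*\Omega$. By the same formula, it is a positive multiple of $\re(e^{i\theta_u}z)\,dt\wedge dV$. It follows that $u$ is a $\delta$-geodesic if and only if
\begin{equation}\label{SL}
Q(W)=\beta.
\end{equation}
In particular, \eqref{SL} forces every slice to be positive. For paths of positive functions an equivalent form, which gives \eqref{geo} when $\delta=0$, is
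\begin{equation}\label{expl}
\begin{gathered}
u_{tt}=\cR-\delta\tan\theta_u,\\
\cR=\sec\theta_u\,\re\left(e^{i\theta_u}\nabla u_t^{T}(\nabla^2u+A-iG)^{-1}\nabla u_t\right).
\end{gathered}
\end{equation}
Moreover, when $|\theta_u|<\frac\pi2$, the quantities $\beta-Q(W)$ and $u_{tt}-\cR+\delta\tan\theta_u$ have the same sign. Since the derivative of $Q$ is negative definite, \eqref{SL} and \eqref{expl} are elliptic for $\delta>0$.

The Liouville forms of two charts differ by $dw$, where $w$ vanishes to second order on $L$. If $L_u$ is a graph in the second chart, we give it the potential $u+w$ there. Along a path, the Liouville form pulls back to $du-h\,dt$, so $h$ is unchanged. Thus \eqref{geo} and \eqref{dgeo} do not depend on the chart. They are also invariant under the \emph{conjugation}
\[
(\omega,J,\Omega,u,\theta)\longmapsto(-\omega,-J,\bar\Omega,-u,-\theta).
\]

\begin{lemma}\label{comp}
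In a given chart, a $\delta$-geodesic $u$ is determined by its endpoints. If $\tilde u\in C^{1,1}$ is a geodesic with the same endpoints and $|\tan\theta_{\tilde u}|\leq C$, $|\theta_{\tilde u}|<\frac\pi2$, then $|u-\tilde u|\leq (C+1)\delta$.
\end{lemma}

\begin{proof}
Let $v=\tilde u+(C+1)\delta\,t(t-1)$. Then $v_{tt}-\cR+\delta\tan\theta_v\geq\delta$ almost everywhere. Suppose that $v-u$ has an interior maximum. By Bony's maximum principle \cite{Bony}, a limit of $2$-jets of $v$ satisfies this inequality, has the same gradient as $u$, and has Hessian at most $\bn^2u$. The first property gives $Q(W)<\beta$ for this jet, while the other two give $Q(W)\geq\beta$. Hence $v\leq u$. The opposite bound is proved in the same way. For uniqueness, compare $u\pm\kappa\,t(t-1)$ with a second $\delta$-geodesic and let $\kappa\to0$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S3}
The next proposition also supplies the starting point for the continuity method in Section \ref{S4}.

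\begin{proposition}\label{small}
On a closed $n$-manifold $M$, consider the equation
\[
u_{tt}=\cR(x,\nabla u,\nabla^2u,\nabla u_t)+\delta\,\mathcal T(x,\nabla u,\nabla^2u).
\]
Assume that, for small $(\nabla u,\nabla^2u)$, the functions $\cR,\mathcal T$ are smooth, $\cR$ is a quadratic form in $\nabla u_t$, and the linearization is elliptic for $0<\delta\leq1$. Let $m\geq n+6$. There is $C$ such that, if
\[
\mu:=\delta+\|u_0\|_{C^{m+2}}+\|u_1\|_{C^{m+2}}\leq C^{-1},
\]
then there is a smooth solution joining $u_0$ to $u_1$ with $\|u\|_{H^m(M\times[0,1])}\leq C\mu$.
\end{proposition}

\begin{proof}
For $\sigma\in[0,1]$, take boundary values $\sigma u_i$ and subtract $(1-\sigma)\delta\,\mathcal T(x,0,0)$ from the right side. At $\sigma=0$, the function $u=0$ is a solution. The linearization has no term of order zero, so solvability is an open condition. An $H^m$ bound gives a $C^4$ bound, and then closedness by Schauder theory. It therefore suffices to show that, for $\mu\leq\eta$ with $\eta$ small,
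\begin{equation}\label{boot}
\|u\|_{H^m}\leq\eta\quad\Longrightarrow\quad\|u\|_{H^m}\leq C(\eta^2+\mu).
\end{equation}
Indeed, we can then take $\eta=4C\mu$.

Write the linearized operator as
\[
\mathcal P=\partial_t^2+2b^j\partial_t\nabla_j+a^{jk}\nabla_j\nabla_k+c^j\nabla_j.
\]
By the Sobolev inequality, $a,b,c$ are $O(\eta)$ in $C^2$. Ellipticity means $\hat a:=a-b\otimes b>0$. Put
\[
w=u-\sigma((1-t)u_0+tu_1),\qquad V=\nabla^mw,\qquad T=\partial_t+b^j\nabla_j,
\]
and $e=|TV|^2+\hat a^{jk}\langle\nabla_jV,\nabla_kV\rangle$. Applying $\nabla^m$ to the equation, we find
\begin{equation}\label{diffm}
\mathcal PV_{I}=-\sum_{l=1}^m\left(2\nabla_{i_l}b^j\,T\nabla_j+\nabla_{i_l}\hat a^{jk}\,\nabla_j\nabla_k\right)\nabla^{m-1}_{I\setminus i_l}w+\mathcal E_I .
\end{equation}
Apart from contributions of the boundary data, the terms of $\mathcal E$ contain derivatives of $u$ of order at most $m$, and at most one factor has order above $\frac m2+2$. Each of these terms is at least quadratic in $u$ or carries a factor $\delta$. Hence $\|\mathcal E\|_{L^2}\leq C(\eta^2+\mu)$.

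A nonnegative function on $\mathbf R$ satisfies $|f'|^2\leq2f\sup|f''|$. Apply this along geodesics of $M$ to $\hat a(e_j\pm e_k,e_j\pm e_k)$, in a parallel frame which diagonalizes $\hat a$ at a given point. We get
\[
|\nabla\hat a^{jk}|^2\leq C\eta(\hat a^{jj}+\hat a^{kk})
\]
at that point. So the sum in \eqref{diffm} is bounded by $C\sqrt{\eta e}$, up to curvature terms which we include in $\mathcal E$.

Since $V$ vanishes at $t=0,1$, integration by parts gives
\[
-\int\langle V,\mathcal PV\rangle\geq\int e-C\eta\int|V|^2 .
\]
Integrating $T(t|V|^2)$ gives $\int|V|^2\leq C\int e$. Combining these with \eqref{diffm}, we obtain $\|V\|_{L^2}\leq C(\eta^2+\mu)$. The equation itself gives $\|w_{tt}\|_{H^{m-2}}\leq C(\eta^2+\mu)$. Finally, as $w$ vanishes on the boundary, the Poincar\'e inequality and integration by parts yield
\[
\|w\|_{H^m}\leq C\left(\|w_{tt}\|_{H^{m-2}}+\|\nabla^mw\|_{L^2}\right).
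\]
This proves \eqref{boot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $m\geq n+6$ with $m>k+\frac{n+1}2$. Apply Proposition \ref{small} to \eqref{expl} and let $\delta\to0$. The limit is a $C^k$ geodesic of small $C^2$ norm, so it is uniformly positive. By Lemma \ref{comp}, there is no other uniformly positive $C^{1,1}$ geodesic with these endpoints.

For \eqref{Don}, write $\Phi=\vp_*+u$ and $\rho=1+\Delta\vp_*+\Delta u$, and use the equation $u_{tt}=(|\nabla u_t|^2+\delta)/\rho$. Here
\[
\hat a=\rho^{-2}\left((|\nabla u_t|^2+\delta)g-\nabla u_t\otimes\nabla u_t\right)>0,
\]
so Proposition \ref{small} applies again.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}
Fix a tilted chart. By \eqref{beta}, there are $r_0,\eta>0$ such that
\[
\eta\leq\beta\leq\pi-\eta\quad\text{for }|p|\leq r_0.
\]
All functions in this section have $|\nabla u|<r_0$. By \eqref{phase}, a function $w$ is positive exactly when $Q(S_w)<\beta$. A matrix with $Q\leq\pi-\eta$ has all eigenvalues at least $-\cot\eta$. So there is $C_0$ such that
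\begin{equation}\label{semi}
\nabla^2w\geq-C_0g,\qquad|\nabla w|^2\leq4C_0\sup|w|,\qquad\bn^2u\geq-C_0\bar g
\end{equation}
for every positive $w$ and every $\delta$-geodesic $u$. The second inequality follows from the first by restricting $w$ to geodesics of $L$.

\begin{lemma}[\cite{Yuan,GChen}]\label{conc}
The set of symmetric matrices with $Q<\pi$ is convex, and $\cot Q$ is concave on it.
\end{lemma}

\begin{proof}
Convexity is proved in \cite{Yuan}. It suffices to check concavity as a function of the eigenvalues. With $a_j=\arccot\lambda_j$, along a line we have
\[
(\cot Q)''=-2\sin^{-2}Q\left(\sum\cot a_j\,(a_j')^2-\cot Q\,\Big(\sum a_j'\Big)^2\right).
\]
If $a,b>0$ and $a+b<\pi$, then $\cot a+\cot b>0$, and
\[
\cot a\;y_1^2+\cot b\;y_2^2\geq\frac{\cot a\cot b}{\cot a+\cot b}(y_1+y_2)^2\geq\cot(a+b)(y_1+y_2)^2 .
\]
Induction completes the proof.
\end{proof}

Let $u$ be a $\delta$-geodesic, so that $\cot Q(W)=\cot\beta$. The indices $a,b$ now run over $0,\dots,n$, where $0$ stands for $s$, and $j,k$ run over $1,\dots,n$. Subscripts denote covariant derivatives. The derivative of $\cot Q$ at $W$ is
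\[
P=\sin^{-2}\beta\,(1+W^2)^{-1}.
\]
The linearized operator is
\[
\cL=F^{ab}\bn_a\bn_b+B^k\nabla_k,\qquad F=EPE,\qquad B^k=\tr(P\,\partial_{p_k}W)-\partial_{p_k}\cot\beta .
\]
The matrices $P$ and $PW$ are bounded. Also, some eigenvalue of $W$ has $\arccot\lambda\in[\frac\eta{n+1},\pi-\eta]$. Hence
\begin{equation}\label{coef}
|F|+|F\bn^2u|+|B|\leq C,\qquad\tr F\geq C^{-1},
\end{equation}
with $C$ depending only on the chart.

\begin{lemma}\label{barrier}
For every positive $w$ there are $K_w,c_w,\rho_w>0$, independent of $u$ and $\delta$, such that
\[
\cL(w+K_ws^2-u)\geq c_w\quad\text{wherever }|\nabla u-\nabla w|\leq\rho_w.
\]
\end{lemma}

\begin{proof}
Let $\underline W=E(\bn^2(w+K_ws^2)-\kappa\bar g+A)E$, with coefficients evaluated at $(x,\nabla u)$. Since $Q(S_w)<\beta$, we have $Q(\underline W)\leq\beta$ if $K_w$ is large and $\kappa,\rho_w$ are small. By Lemma \ref{conc}, $\tr(P(\underline W-W))\geq0$, that is,
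\[
F^{ab}(w+K_ws^2-u)_{ab}\geq\kappa\tr F .
\]
By \eqref{coef}, the first order term is absorbed after decreasing $\rho_w$.
\end{proof}

We write $K_0,c_0,\rho_0$ for these constants when $w=0$.

For a vector $\zeta$ tangent to $L\times[0,\sqrt\delta]$, with $L$-component $\xi$, define
\[
N(\zeta)=|\xi|+\Big(\sum_ku_{k\zeta}^2\Big)^{1/2},\qquad\Gamma(\zeta)=\sum_kF^{ab}u_{k\zeta a}u_{k\zeta b}.
\]

\begin{lemma}\label{second}
There is $C$, depending only on the chart and on $\sup|\nabla^2u|$, such that $|\cL\nabla u|\leq C$ and
\[
(\cL\bn^2u)(\zeta,\zeta)\geq-CN(\zeta)\left(N(\zeta)+\sqrt{\Gamma(\zeta)}\right).
\]
\end{lemma}

\begin{proof}
Differentiating the equation once in a direction of $L$ gives the first bound. For the second, let primes denote derivatives along the geodesic with initial velocity $\zeta$, and write $N=N(\zeta)$. Each of $f=A,E,\cot\beta$ satisfies
\[
f'=O(N),\qquad f''=f_{p_k}u_{k\zeta\zeta}+O(N^2).
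\]
Put $H=\bn^2u+A$, so that $W=EHE$. By concavity, $\tr(PW'')\geq(\cot\beta)''$, where
\[
W''=EH''E+(E''HE+EHE'')+2(E'H'E+EH'E')+2E'HE'.
\]
The terms containing $u_{k\zeta\zeta}$ add up to $B^ku_{k\zeta\zeta}$. The rest of the second group contributes $O(N^2)$, since $PW$ is bounded.

The matrix $E'$ has components only along $L$. So the last term involves only $\nabla^2u+A$, and it contributes $O(N^2)$. For the same reason, the third group contributes
\[
4F^{ab}(E^{-1}E')_{ak}H'_{kb},\qquad\text{with }H'_{kb}=u_{k\zeta b}+O(N).
\]
By the Cauchy-Schwarz inequality this is $O(N\sqrt{\Gamma(\zeta)}+N^2)$. Thus
\[
F^{ab}u_{ab\zeta\zeta}+B^ku_{k\zeta\zeta}\geq-CN\left(N+\sqrt{\Gamma(\zeta)}\right).
\]
It remains to commute derivatives. The curvature of $\bar g$ has components only along $L$. So the errors are bounded by a constant times
\[
|\xi|\sum_k|u_{k\zeta}|+|\xi|^2|F\bn^2u|+|\xi|^2,
\]
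which is $O(N^2)$ by \eqref{coef}.
\end{proof}

Let $\Psi(w)=|\nabla^2w+C_0g|^2$. Given $R>nC_0^2$, we shall choose $K$ large and then $\ve$ small, both depending only on $R$ and the chart. Define
\[
\cV=\left\{w\in C^\infty(L)~|~w\text{ is positive},\ |w|<\ve,\ \Psi(w)-Kw<R\right\}.
\]
We require $K\ve\leq1$ and $2\sqrt{C_0\ve}\leq\min(\rho_0,\frac{r_0}2)$. Then $\Psi\leq R+1$ and $|\nabla w|\leq\min(\rho_0,\frac{r_0}2)$ on $\cV$. The choices below remain valid if $\ve$ is decreased.

\begin{proposition}\label{est}
Let $u$ be a $\delta$-geodesic with all slices in $\cV$, and let $\delta$ be small in terms of $R$. Writing $\partial=L\times\{0,1\}$, we have
\begin{gather}
\sup|u|\leq\sup_\partial|u|+C\delta,\qquad\sup(\Psi(u)-Ku)\leq\sup_\partial(\Psi(u)-Ku)+C\delta,\label{e1}\\
|u_t|\leq2\ve+C\delta,\qquad\|u\|_{C^2(L\times[0,1])}\leq C.\label{e2}
\end{gather}
The constant $C$ is independent of $\delta$, and is uniform for endpoints in a compact subset of $\cV$.
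\end{proposition}

\begin{proof}
\emph{Step 1: the spatial Hessian.} Let $v=K_0s^2-u$, so that $\cL v\geq c_0$ everywhere. Note that $s^2\leq\delta$. The maximum principle for $v$, together with $u_{tt}\geq-C_0\delta$, gives the first inequality in \eqref{e1}.

Choose a frame which diagonalizes $\nabla^2u$ at a given point, and put $\Gamma=\sum_j\Gamma(e_j)$. Since $u_{jj}+C_0\geq0$, Lemma \ref{second} gives
\[
\cL\Psi=2\Gamma+2\sum_j(u_{jj}+C_0)(\cL\bn^2u)(e_j,e_j)\geq2\Gamma-C(1+\sqrt\Gamma)\geq-C_R,
\]
where $C_R$ depends only on $R$ and the chart. Take $K=2C_R/c_0$. Then $\cL(\Psi+Kv)>0$, which proves the second inequality in \eqref{e1}.

\emph{Step 2: the boundary.} Let $w=u_0$ and $K'=2\ve+K_w\delta$. The function $w+K_ws^2-u-K't$ is nonpositive on $\partial$. At an interior maximum we would have $\nabla u=\nabla w$, contradicting Lemma \ref{barrier}. So this function is nonpositive, and $u_t\geq-K'$ at $t=0$. The same argument applies at $t=1$. Since $u_{tt}\geq-C_0\delta$, the bound on $u_t$ follows.

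Now $|u-u_0|\leq Ct$ and $|\nabla^2(u-u_0)|\leq C$, so $|\nabla u-\nabla u_0|\leq C\sqrt t$. Hence there is $t_0>0$, independent of $\delta$, such that $v_0=w+K_ws^2-u-(K'+1)t$ satisfies
\[
\cL v_0\geq c_w,\qquad-Ct\leq v_0\leq-t\qquad\text{on }L\times[0,t_0].
\]
For a smooth vector field $Y$ on $L$, Lemma \ref{second} and \eqref{coef} give $|\cL(Y(u-u_0))|\leq C$. By the maximum principle, $|Y(u-u_0)|\leq-Cv_0\leq Ct$ on $L\times[0,t_0]$. Therefore $|\nabla u_t|\leq C$ at $t=0$, and similarly at $t=1$. As the endpoints are positive, \eqref{expl} gives $|u_{tt}|\leq C$ on $\partial$.

\emph{Step 3: the remaining derivatives.} Let $K_1=\sqrt{R+1}+1$, so that $K_1g-\nabla^2u\geq g$. Consider
\[
Z=\max_{\xi\in TL}\left(\bn^2u(\partial_t+\xi,\partial_t+\xi)-K_1|\xi|^2\right)=u_{tt}+\nabla u_t^{T}\,\Pi\,\nabla u_t,
\]
where $\Pi=(K_1g-\nabla^2u)^{-1}$. The maximum is attained at $\xi=\Pi\nabla u_t$. For $\zeta=\partial_t+\xi$ we compute
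\[
\cL Z=(\cL\bn^2u)(\zeta,\zeta)+2F^{ab}\Pi^{jk}u_{j\zeta a}u_{k\zeta b}.
\]
The last term is at least $C^{-1}\Gamma(\zeta)$. Also $N(\zeta)^2\leq C|\nabla u_t|^2\leq C(Z+C_0\delta)$. So Lemma \ref{second} gives
\[
\cL Z\geq-C_R'Z_*,\qquad Z_*=\sup(Z+C_0\delta),
\]
where $C_R'$ depends only on $R$ and the chart. The maximum principle for $Z+C_R'Z_*v/c_0$ yields
\[
Z_*\leq\sup_\partial(Z+C_0\delta)+\frac{C_R'}{c_0}(2\ve+K_0\delta)Z_* .
\]
For small $\ve$ and $\delta$, the last term is at most $\frac12Z_*$. By Step 2 we get $Z_*\leq C$, which bounds $u_{tt}$ and $\nabla u_t$.
\end{proof}

\begin{proposition}\label{exist}
Let $(u_0^\sigma,u_1^\sigma)$, $\sigma\in[0,1]$, be a path in $\cV\times\cV$ starting at $(0,0)$. For all small $\delta$ and all $\sigma$, there is a $\delta$-geodesic joining $u_0^\sigma$ to $u_1^\sigma$ with slices in $\cV$. It depends smoothly on the endpoints.
\end{proposition}

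\begin{proof}
For $\sigma=0$, use Proposition \ref{small}. Openness in $\sigma$ and smooth dependence follow from the implicit function theorem and Lemma \ref{comp}. For fixed $\delta$, by \eqref{e2} and Lemma \ref{conc}, the equation is uniformly elliptic and concave in $\bn^2u$. So the Evans-Krylov estimate up to the boundary (see \cite[Chapter 17]{GT}) and Schauder theory bound all derivatives. A limit of solutions satisfies \eqref{SL}, so its slices are positive. If $\delta$ is small, \eqref{e1} shows that they lie in $\cV$. This proves closedness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $R=n(\Lambda+C_0)^2+2$ and $\ve_0<\ve$. We claim that $\sigma u_i\in\cV$ for $\sigma\in[0,1]$ if $\ve_0$ is small. Only positivity needs to be checked.

Regard \eqref{phase} as a function $\theta(x,p,H)$ of the $2$-jet. Then $|\partial_p\theta|\leq C$ uniformly in $H$, since $(H+A-iG)^{-1}$ is bounded. For small $p$, the number $\theta(x,p,0)+\frac\pi2$ has a positive lower bound. So if $\theta(x,p,H)>-\frac\pi2$, Lemma \ref{conc} gives $\theta(x,p,\sigma H)\geq-\frac\pi2+c(1-\sigma)$ with $c>0$ fixed. Hence
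\[
\theta(x,\sigma p,\sigma H)\geq-\tfrac\pi2+(1-\sigma)(c-C|p|).
\]
By \eqref{semi}, the claim follows.

Propositions \ref{exist} and \ref{est} now give $u^\delta$ and the estimate. The maps $(\iota,h)$ are uniformly Lipschitz, and they converge uniformly along a subsequence as $\delta\to0$. Under such convergence, pullbacks of smooth forms converge weakly. So the limit solves \eqref{geo} and has $\re\Omega\geq0$ on each slice.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}
Choose smooth functions $\tilde\alpha_\pm>\alpha_\pm$ with $n\tilde\alpha_\pm<\frac\pi2\mp\theta_L$. Note that $\tilde\alpha_\pm<\frac\pi2$. Take two charts whose fibers are tangent along $L$ to
\[
V_\pm=(\cos\tilde\alpha_\pm\pm\sin\tilde\alpha_\pm\,J)TL .
\]
The first is tilted. The second is tilted for the conjugate structure. Let $\cV^\pm$ be the corresponding sets from Section \ref{S4}, with common constants $R$ and $\ve$.

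At a point of $L$, consider a plane whose Hessian $H$ in the orthogonal chart has eigenvalues $\tan\gamma_j$. Its phase is $\theta_L+\sum\gamma_j$. It fails to be transversal to $V_\pm$ exactly when some $\gamma_j$ equals $\pm\tilde\alpha_\pm$. The planes allowed by \eqref{hyp} therefore form a compact family of positive planes transversal to $V_+$ and $V_-$. Choose $R$ so that $\Psi<R-2$ on this family in both tilted charts.

Consider those $u\in C^\infty(L)$, in the orthogonal chart, for which $L_u$ is a graph in both tilted charts, with potentials in $\cV^+$ and $\cV^-$. This set is open. Let $\cU$ be its component containing $0$.

If $u$ satisfies \eqref{hyp}, then so does $\sigma u$ for $\sigma\in[0,1]$, and $|\nabla u|\leq C\sqrt{\ve_0}$. For small $\ve_0$, the projections of $L_{\sigma u}$ in the tilted charts are local diffeomorphisms. They are diffeomorphisms, since this is so at $\sigma=0$. The potentials there are $O(\ve_0)$. Hence $u\in\cU$.

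We claim that, if $\ve$ is small, every $u\in\cU$ satisfies
\begin{equation}\label{pinch}
-(\tan\tilde\alpha_-)g\leq\nabla^2u\leq(\tan\tilde\alpha_+)g .
\end{equation}
Indeed, $L_u$ lies within distance $C\sqrt\ve$ of $L$. Since $\Psi\leq R+1$, its tangent planes are uniformly transversal to the fibers of both tilted charts. So along a path in $\cU$ starting at $0$, the Hessian cannot reach the boundary of the range \eqref{pinch}. For small $\ve$, \eqref{pinch} and $|\nabla u|\leq C\sqrt\ve$ imply
\begin{equation}\label{upos}
|\theta_u|\leq\tfrac\pi2-c
\end{equation}
for a fixed $c>0$.

\begin{proof}[Proof of Theorem \ref{T1}]
We prove the theorem for any $u_0,u_1\in\cU$. Join $(0,0)$ to $(u_0,u_1)$ by a path in $\cU\times\cU$. For small $\delta$, Proposition \ref{exist} in the first tilted chart gives a continuous family of $\delta$-geodesics $u^{\delta,\sigma}$.

Let $I$ be the set of $\sigma$ for which all slices of $u^{\delta,\sigma}$ belong to $\cU$. It is open, and it contains $0$ by Proposition \ref{small}. Suppose that $\sigma_l\in I$ and $\sigma_l\to\sigma$. The Hessians are uniformly bounded in the second tilted chart, and by \eqref{pinch} also in the orthogonal chart. So the limit is a path of graphs in all three charts. Equation \eqref{dgeo} is invariant under change of chart and under conjugation. We may therefore apply \eqref{e1} in the second tilted chart. For small $\delta$, it shows that the strict inequalities defining $\cV^-$ persist in the limit. Hence $I=[0,1]$.

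By \eqref{e2}, the maps $(\iota,h)$ for $\sigma=1$ are uniformly Lipschitz in the first tilted chart. By \eqref{pinch}, the same holds in the orthogonal chart. As in the proof of Theorem \ref{T2}, a subsequence converges as $\delta\to0$ to a geodesic $u\in C^{1,1}$. The bounds \eqref{pinch} pass to the limit, so \eqref{upos} holds almost everywhere. Lemma \ref{comp} gives uniqueness, and also convergence of the whole family.
\end{proof}

\section{Proof of Corollary \ref{C4}}\label{S6}
For a function $Y$ along a path, define $D_tY$ by
\[
(D_tY)\,dt\wedge\iota^*\re\Omega=dY\wedge\iota^*\re\Omega .
\]
We use the following result of Solomon \cite{S2}: $D$ is the Levi-Civita connection of the metric, and its sectional curvature is nonpositive. (The constant functions, which are excluded in \cite{S2}, form a parallel factor.) Equation \eqref{dgeo} reads $D_th=-\delta\tan\theta$. By \eqref{upos}, $\|D_th\|\leq C\delta$ in $\cU$.

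We also need the following inequality, which expresses the convexity of Solomon's functional \cite{S1}. Move $L_u$ with a parameter $r$, and let $Y=\partial_ru$. Put $\nu=e^{-i\theta}\Omega|_{L_u}$, and take gradients in the metric induced on $L_u$. The velocity $v=J\nabla Y+\tan\theta\,\nabla Y$ satisfies $v\lrcorner\re\Omega=0$ and $v\lrcorner\im\Omega=\sec\theta\,\nabla Y\lrcorner\nu$ on $L_u$. Since $\Omega$ is closed,
\begin{equation}\label{force}
\langle D_r\tan\theta,Y\rangle=\int_{L_u}Y\,d(\sec\theta\,\nabla Y\lrcorner\nu)=-\int_{L_u}\sec\theta\,|\nabla Y|^2\nu\leq0 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{C4}]
Let $\ell(u_0,u_1)$ be the length of the geodesic from Section \ref{S5}. It is the limit of the lengths of the $\delta$-geodesics, so $d\leq\ell$. By \eqref{upos}, $\ell>0$ when $u_0\neq u_1$. By \eqref{e2}, $\ell$ is bounded on $\cU\times\cU$.

Fix $w\in\cU$ and a smooth path $\gamma:[0,1]\to\cU$. For small $\delta$, Section \ref{S5} gives a smooth family $u(\cdot,\cdot,r)$ of $\delta$-geodesics in $\cU$ from $w$ to $\gamma(r)$. Let $Y=\partial_ru$. By the curvature bound and \eqref{force},
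\[
\langle D_tD_tY,Y\rangle\geq\langle D_rD_th,Y\rangle\geq0 .
\]
Hence $\|Y\|$ is convex in $t$. As $Y=0$ at $t=0$ and $Y=\gamma'$ at $t=1$, we get
\begin{equation}\label{jac}
\|Y\|\leq\|\gamma'\|,\qquad\langle D_tY,Y\rangle|_{t=1}\geq\|\gamma'\|^2 .
\end{equation}
Let $\mathcal E(r)=\frac12\int_0^1\|h\|^2dt$. Then $\mathcal E(r)\to\frac12\ell(w,\gamma(r))^2$ as $\delta\to0$, and
\begin{equation}\label{var}
\mathcal E'(r)=\langle\gamma',h|_{t=1}\rangle-\int_0^1\langle Y,D_th\rangle dt=\langle\gamma',h|_{t=1}\rangle+O(\delta\|\gamma'\|).
\end{equation}
Since $\|h\|=\sqrt{2\mathcal E}+O(\delta)$, it follows that
\[
\left(\sqrt{2\mathcal E+\delta}\right)'\leq(1+C\sqrt\delta)\|\gamma'\| .
\]
Taking $w=\gamma(0)$ and letting $\delta\to0$, we see that $\ell(\gamma(0),\gamma(1))$ is at most the length of $\gamma$. Thus $d=\ell$, and $d$ is a metric.

Now let $\gamma$ be a $\delta'$-geodesic from $u_0$ to $u_1$, and let $w\in\cU$ be arbitrary. By \eqref{jac}, for small $\delta$,
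\[
\frac{d}{dr}\langle\gamma',h|_{t=1}\rangle=\langle D_r\gamma',h|_{t=1}\rangle+\langle Y,D_tY\rangle|_{t=1}\geq d(u_0,u_1)^2-C\delta',
\]
with $C$ independent of $w$. Combining this with \eqref{var} and letting $\delta\to0$, we find that $m=\gamma(\frac12)$ satisfies
\[
d(w,m)^2\leq\tfrac12d(w,u_0)^2+\tfrac12d(w,u_1)^2-\tfrac14d(u_0,u_1)^2+C\delta'
\]
for all $w\in\cU$. Since $d$ is bounded, any two points of the completion also have such approximate midpoints, with arbitrarily small error. Take $w$ to be each endpoint, and then another approximate midpoint. This shows that the approximate midpoints form a Cauchy family as the error tends to zero. Their limit satisfies the inequality without error. This is the Bruhat-Tits inequality, which characterizes complete $\mathrm{CAT}(0)$ spaces.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bony} J.-M. Bony, \emph{Principe du maximum dans les espaces de Sobolev}, C. R. Acad. Sci. Paris 265 (1967).
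\bibitem{CC} E. Calabi, X. Chen, \emph{The space of K\"ahler metrics II}, J. Differential Geom. 61 (2002).
\bibitem{GChen} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. 225 (2021).
\bibitem{Chen} X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem{CFH} X. Chen, M. Feldman, J. Hu, \emph{Geodesic convexity of small neighborhood in the space of K\"ahler potentials}, arXiv:1805.02373.
\bibitem{CH} X. Chen, W. He, \emph{The space of volume forms}, Int. Math. Res. Not. (2011).
\bibitem{Chu} J. Chu, \emph{$C^{1,1}$ regularity of geodesics in the space of volume forms}, arXiv preprint (2018).
\bibitem{CCL} J. Chu, T. Collins, M.-C. Lee, \emph{The space of almost calibrated $(1,1)$-forms on a compact K\"ahler manifold}, Geom. Topol. 25 (2021).
\bibitem{CTW} J. Chu, V. Tosatti, B. Weinkove, \emph{On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).
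\bibitem{CY} T. Collins, S.-T. Yau, \emph{Moment maps, nonlinear PDE and stability in mirror symmetry, I: geodesics}, Ann. PDE 7 (2021).
\bibitem{DL} T. Darvas, L. Lempert, \emph{Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. 19 (2012).
\bibitem{Del} M. Dellatorre, \emph{The degenerate special Lagrangian equation on Riemannian manifolds}, Int. Math. Res. Not. (2021).
\bibitem{Don} S. Donaldson, \emph{Nahm's equations and free-boundary problems}, in The many facets of geometry, Oxford Univ. Press, 2010.
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Hu1} J. Hu, \emph{An obstacle for higher regularity of geodesics in the space of K\"ahler potentials}, arXiv:1808.03498.
\bibitem{Hu2} J. Hu, \emph{The preservation of convexity by geodesics in the space of K\"ahler potentials on complex affine manifolds}, arXiv preprint (2022).
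\bibitem{OR} O. Oleinik, E. Radkevich, \emph{Second order equations with nonnegative characteristic form}, Plenum Press, 1973.
\bibitem{RS} Y. Rubinstein, J. Solomon, \emph{The degenerate special Lagrangian equation}, Adv. Math. 310 (2017).
\bibitem{S1} J. Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. 357 (2013).
\bibitem{S2} J. Solomon, \emph{Curvature of the space of positive Lagrangians}, Geom. Funct. Anal. 24 (2014).
\bibitem{SY1} J. Solomon, A. Yuval, \emph{Geodesics of positive Lagrangians in Milnor fibers}, Int. Math. Res. Not. (2017).
\bibitem{SY2} J. Solomon, A. Yuval, \emph{Geodesics of positive Lagrangians from special Lagrangians with boundary}, arXiv preprint (2020).
\bibitem{Yuan} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. 134 (2006).
\end{thebibliography}

\end{document}
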